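\documentclass[12pt]{amsart}

\usepackage{a4wide}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\newcommand\wg{\widetilde{g}}
\newcommand\RR{\mathbb{R}}
\newcommand\PP{\mathbb{P}}
\newcommand\MM{\mathcal{M}}
\newcommand\CC{\mathcal{C}}
\newcommand\Par{\operatorname{Par}}
\newcommand\gr{\operatorname{gr}}
\newcommand\lm{{\lambda/\mu}}

\title[Positivity for arbitrary parameters and inhomogeneous TASEP]
{Refined dual stable Grothendieck positivity for arbitrary parameters and the
boundary of inhomogeneous TASEP}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The refined dual stable Grothendieck polynomials deform the Schur functions by
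a sequence of parameters $t=(t_1,t_2,\dots)$. For every nonnegative sequence
with $\sum_k 1/(1+t_k)=\infty$ we classify the specializations that are
nonnegative on these polynomials, both for straight shapes and for skew shapes.
They correspond to measures on the real line that obey a quantization rule of
Wallach type. The divergence condition is sharp: the classification fails for
every sequence that violates it. We then find all nonnegative eigenfunctions of
the totally asymmetric simple exclusion process with step initial condition and
arbitrary bounded particle speeds. The proof combines the Jacobi--Trudi formula
with an area estimate in the Pad\'e table. At $t=0$ it is an elementary proof
of the Edrei--Thoma theorem.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Lambda$ be the algebra of symmetric functions over $\RR$. It is freely
generated by $h_1,h_2,\dots$, so a homomorphism $\rho:\Lambda\to\RR$ is the
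same thing as a power series $H(z)=\sum_{n\ge0}\rho(h_n)z^n$ with constant
term $1$. We write $f(H)$ for $\rho(f)$. By the Jacobi--Trudi formula the
numbers $s_\lambda(H)$ are minors of a Toeplitz matrix. The following classical
theorem decides when they are all nonnegative.

\begin{thm}\cite{Edrei,Thoma}\label{thm:ET}
We have $s_\lambda(H)\ge0$ for all partitions $\lambda$ if and only if
\[
H(z)=e^{\gamma z}\prod_{i\ge1}\frac{1+\beta_iz}{1-\alpha_iz}
\]
for some $\alpha_i,\beta_i,\gamma\ge0$ with $\sum_i(\alpha_i+\beta_i)<\infty$.
\end{thm}

Aissen, Schoenberg, and Whitney \cite{ASW} reduced this to the case of an
entire function without zeros, which Edrei settled by Nevanlinna theory. For
later proofs see \cite{Matveev,Okounkov,VK}.

Galashin, Grinberg, and Liu \cite{GGL} defined the refined dual stable
Grothendieck polynomials $\wg_\lm(x;t)$. They equal $s_\lm$ at $t=(0,0,\dots)$
and the polynomials $g_\lm$ of Lam and Pylyavskyy \cite{LP} at
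$t=(1,1,\dots)$. Throughout, $t$ is a sequence of nonnegative real numbers, and
\[
\tau_k(z)=(1-t_1z)\cdots(1-t_kz),\qquad H_k=H/\tau_k\qquad(k\ge0).
\]
Our starting point is the following Jacobi--Trudi formula.

\begin{thm}\cite{Kim,MS}\label{thm:JT}
If $\lambda$ and $\mu$ have at most $k$ parts, then
\[
\wg_\lm(H;t)=\det\big(h_{\lambda_i-\mu_j-i+j}(H\tau_{j-1}/\tau_{i-1})\big)_{1\le i,j\le k},
\]
where the left side is $0$ if $\mu\not\subseteq\lambda$.
\end{thm}

Call $H$ \emph{$t$-positive} if $\wg_\lambda(H;t)\ge0$ for all $\lambda$, and
\emph{skew $t$-positive} if $\wg_\lm(H;t)\ge0$ for all $\lm$. We ask what
replaces Theorem~\ref{thm:ET} for a general sequence $t$.

Yeliussizov \cite{Yel} classified the positive specializations of the stable
Grothendieck polynomials $G_\lambda$. For the dual polynomials $g_\lambda$ he
constructed a class of positive specializations and conjectured that it is
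complete. Shifted and $q$-Whittaker analogues of his theorem on $G_\lambda$ are
in \cite{GY,Marberg}. The polynomials $\wg_\lm$ also describe last passage
percolation and the totally asymmetric simple exclusion process (TASEP), with
the $t_i$ as particle speeds \cite{IMS,MS}. Gorin and Korotkikh \cite{GK}
studied the Martin boundary of homogeneous TASEP in discrete time and
constructed a large family of Gibbs measures for it.

To state our results, let $L[b,a]$ be Lebesgue measure on the interval $[b,a]$.
For a compactly supported measure $\nu$ on $\RR$ put
\[
E_\nu(z)=\exp\int\frac{z}{1-sz}\,d\nu(s).
\]
Let $\MM$ be the set of finite positive compactly supported measures whose
restriction to $(-\infty,0)$ is $\sum_{j\ge1}L[-\beta_j,0]$ for some
$\beta_1\ge\beta_2\ge\dots\ge0$.

\begin{defn}\label{defn:adm}
A measure $\nu\in\MM$ is \emph{$t$-admissible} if for every $k\ge1$ there are
numbers $a_1\ge\dots\ge a_k\ge0$, depending on $k$, such that
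\[
\nu+\sum_{i=1}^kL[0,t_i]-\sum_{i=1}^kL[0,a_i]
\]
is a positive measure supported in $(-\infty,a_k]$.
\end{defn}

In words, $\nu+\sum_{i\le k}L[0,t_i]$ is unrestricted on an initial interval
$[0,a_k]$ where it dominates $k$ times Lebesgue measure. Beyond that interval
its density must be a weakly decreasing integer less than $k$.

\begin{thm}\label{thm:main}
Suppose that
\begin{equation}\label{eq:div}
\sum_{k\ge1}\frac1{1+t_k}=\infty.
\end{equation}
Then $H$ is $t$-positive if and only if $H=E_\nu$ for a $t$-admissible measure
$\nu$. It is skew $t$-positive if and only if $H=E_\nu$ for a measure $\nu$
that is admissible for every tail $(t_j,t_{j+1},\dots)$.

If \eqref{eq:div} fails, then some skew $t$-positive series is not of the form
$E_\nu$.
\end{thm}

Our second result concerns TASEP. Let
$q(\lambda)=\sum_{i:\lambda_i>\lambda_{i+1}}t_i$. For $\gamma\ge0$ let
$\Phi_\gamma$ be the convex set of functions $\phi\ge0$ on partitions such that
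$\phi(\emptyset)=1$ and
\begin{equation}\label{eq:harm}
\sum_{\kappa=\lambda+\square}\phi(\kappa)=(\gamma+q(\lambda))\,\phi(\lambda)
\qquad\text{for all }\lambda,
\end{equation}
where $\kappa$ runs over the partitions obtained from $\lambda$ by adding a
cell. For $t=0$ and $\gamma=1$ these are the harmonic functions on Young's
lattice. For positive $t_i$ they are, after a rescaling, the nonnegative
eigenfunctions of TASEP with speeds $t_i$; see Remark~\ref{rem:tasep}.

\begin{thm}\label{thm:tasep}
Suppose that $t$ is bounded. The extreme points of $\Phi_\gamma$ are exactly
the functions $\lambda\mapsto\wg_\lambda(E_\nu;t)$, where $\nu$ is
$t$-admissible and $\nu(\RR)=\gamma$. Every element of $\Phi_\gamma$ is a
mixture of these functions in a unique way.
\end{thm}

The main idea is to factor $H$ along a path in a Pad\'e table. Each step
contributes a fraction $(1-bz)/(1-az)$ and an error. The first two coefficients
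of the Pad\'e numerators map each square of the table to a positively oriented
triangle in the plane. These triangles have finite total area, and this forces
the errors to be small. Pad\'e tables of totally positive sequences were
studied by Arms and Edrei \cite{AE}, who took Theorem~\ref{thm:ET} as their
input. We do not use that theorem.

Section~\ref{sec:prelim} fixes notation. Section~\ref{sec:main} restates
Theorem~\ref{thm:main} in two parts and discusses special cases.
Sections~\ref{sec:proof1} and \ref{sec:proof2} contain the proofs.

\section{Preliminaries}\label{sec:prelim}

\subsection{Basic definitions}
We write $\Par_k$ for the set of partitions with at most $k$ parts, $(n^k)$ for
the rectangle with $k$ rows of length $n$, and $\epsilon_i$ for the $i$th unit
vector. Limits of power series are taken coefficientwise, and $F\preceq G$
means that $G-F$ has nonnegative coefficients. The \emph{growth rate} of $F$ is
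$\gr(F)=\limsup_n|h_n(F)|^{1/n}$.

The identity $s_\lambda(FG)=\sum_\mu s_\mu(F)s_\lm(G)$ has the following
consequence. If $s_\lambda(F)\ge0$ on $\Par_k$, then the same holds for
$F/(1-z)$, and $s_\lambda(Fe^{\varepsilon z})>0$ on $\Par_k$ for every
$\varepsilon>0$.

\subsection{Refined dual stable Grothendieck polynomials}
A reverse plane partition is a filling of $\lm$ with positive integers that
weakly increase along rows and columns. Give it a factor $x_i$ for each column
containing $i$, and a factor $t_i$ for each vertical pair of equal entries in
rows $i$ and $i+1$. The sum of these weights is $\wg_\lm(x;t)$. It lies in
$\Lambda$ \cite{GGL} and its top degree part is $s_\lm$, so the $\wg_\lambda$
form a basis of $\Lambda$.

By definition $\wg_\lm$ is the product of the polynomials of the connected
components of $\lm$. Moving a shape down by $j$ rows replaces $t$ with the tail
$t^{(j)}=(t_{j+1},t_{j+2},\dots)$. Separating small entries from large entries
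gives
\begin{equation}\label{eq:branch}
\wg_\lm(FG;t)=\sum_\kappa\wg_{\kappa/\mu}(F;t)\,\wg_{\lambda/\kappa}(G;t).
\end{equation}
Thus skew $t$-positive series are closed under products and limits.

We record three consequences of Theorem~\ref{thm:JT}. Column operations give
the first, row operations then give the second, and reflecting the matrix in
its antidiagonal gives the third:
\begin{align}
\wg_\lambda(H;t)&=\det\big(h_{\lambda_i-i+j}(H_{i-1})\big)_{1\le i,j\le k}
\qquad(\lambda\in\Par_k),\label{eq:straight}\\
\wg_{(n^k)}(H;t)&=s_{(n^k)}(H_{k-1}),\label{eq:rect}\\
\wg_{(n^k)/\mu}(H;t)&=\wg_{(n-\mu_k,\dots,n-\mu_1)}(H;t_{k-1},\dots,t_1).
\label{eq:rot}
\end{align}

\subsection{Measures}
The coefficient of $z^{n+1}$ in $\log E_\nu$ is $\int s^n\,d\nu$. Hence
$h_1(E_\nu)=\nu(\RR)$, and $E_\nu$ determines $\nu$, even among compactly
supported signed measures. For $b\le a$ put
\[
B_{a,b}(z)=E_{L[b,a]}(z)=\frac{1-bz}{1-az}=1+\frac{(a-b)z}{1-az}.
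\]
For $\Gamma>0$ let $\CC_\Gamma$ be the set of series $E_\nu$ such that
$\nu\in\MM$ is supported in $[-\Gamma,2\Gamma]$ and $\nu(\RR)\le\Gamma$.

\begin{lem}\label{lem:meas}
\leavevmode
\begin{enumerate}
\item The set $\CC_\Gamma$ is compact.
\item If $\nu\in\MM$, then $E_\nu\succeq0$ and $\nu$ is supported in
$(-\infty,\gr(E_\nu)]$.
\item If $\nu\in\MM$ is supported in $(-\infty,\theta]$ with $\theta\ge0$, then
$E_\nu$ is a limit of finite products of series $B_{a,b}$ with $a\ge0$ and
$b\le\min(a,\theta)$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Take a sequence of such measures. After passing to a subsequence, the
measures converge weakly and each parameter $\beta_j$ converges. Since
$\beta_j\le\Gamma/j$, only boundedly many $j$ contribute on
$(-\infty,-\delta)$ for a given $\delta>0$. So the limit lies in $\MM$.

(2) Let $\sigma$ be the restriction of $\nu$ to $[0,\infty)$. Then
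$E_\nu=E_\sigma\prod_j(1+\beta_jz)\succeq\log E_\sigma\succeq0$. Therefore
$\int s^n\,d\sigma\le h_{n+1}(E_\nu)$ for all $n$.

(3) We have $1+\beta_jz=B_{0,-\beta_j}$, and $\sigma$ is a weak limit of
finitely supported measures on $[0,\theta]$. A point mass $\gamma$ at $b$ gives
the series $\lim_m(B_{b+\gamma/m,\,b})^m$.
\end{proof}

\section{Main results}\label{sec:main}

We split Theorem~\ref{thm:main} into two statements.

\begin{thm}\label{thm:class}
If $\nu$ is $t$-admissible, then $E_\nu$ is $t$-positive. If \eqref{eq:div}
holds, then every $t$-positive series arises in this way. For any $t$, a series
is skew $t$-positive if and only if it is $t^{(j)}$-positive for all $j\ge0$.
\end{thm}

\begin{thm}\label{thm:sharp}
Suppose that \eqref{eq:div} fails, and let $m$ be the number of zeros in $t$.
For small $\varepsilon>0$ the series $e^{z+\varepsilon z^2}/(1-z)^m$ is skew
$t$-positive and is not of the form $E_\nu$.
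\end{thm}

We do not classify the $t$-positive series when \eqref{eq:div} fails.

\begin{remark}
Let $t$ consist of $m\ge1$ zeros followed by ones, and let $H=(1-z)^{-s}$ with
$s\ge0$, so that $\nu=sL[0,1]$. The $k$th condition in
Definition~\ref{defn:adm} says that $s$ is an integer or $s\ge\min(k,m)$. Hence
$H$ is $t$-positive exactly when
\[
s\in\{0,1,\dots,m-1\}\cup[m,\infty).
\]
This is a Wallach set \cite{Wallach}. For general $t$, admissibility imposes a
constraint of this kind at every point of the positive axis.
\end{remark}

\begin{remark}
Straight and skew positivity differ in general. For $t=(2,1,1,\dots)$ the
measure $L[2,3]$ is $t$-admissible but not $t^{(1)}$-admissible. Indeed,
$\wg_{(1,1,1)/(1)}(B_{3,2};t)=-1$.
\end{remark}

\begin{remark}\label{rem:tasep}
Let $t_0,t_1,t_2,\dots$ be positive. Encode a particle configuration by a
partition $\lambda$, with the $i$th particle at $\lambda_i-i$. In TASEP this
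particle jumps one step to the right at rate $t_{i-1}$ if that site is empty.
The step initial condition is $\lambda=\emptyset$, and the generator is
\[
\mathcal Lf(\lambda)=\sum_{\lambda+\epsilon_i\text{ a partition}}
t_{i-1}\big(f(\lambda+\epsilon_i)-f(\lambda)\big).
\]
Put $\phi(\lambda)=f(\lambda)\prod_it_{i-1}^{\lambda_i}$. Then
$\mathcal Lf=(\gamma-t_0)f$ is equivalent to \eqref{eq:harm}. So
Theorem~\ref{thm:tasep} lists all nonnegative eigenfunctions of $\mathcal L$,
and the case $\gamma=t_0$ is the minimal Martin boundary. The constant function
corresponds to $\nu=L[0,t_0]$. Condition \eqref{eq:div} also has a meaning
here: it says that almost surely only finitely many particles move in finite
time.
\end{remark}

When $t$ is constant, the two notions of positivity agree and admissibility
simplifies. The case $\theta=0$ below is Theorem~\ref{thm:ET}, and $\theta=1$
is the case considered in \cite{Yel}.

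\begin{cor}
Let $t=(\theta,\theta,\dots)$. Then $H$ is $t$-positive if and only if
\[
H(z)=\prod_{i\ge1}\frac{(1-\theta z)(1+\beta_iz)}{1-(\theta+\alpha_i)z}\cdot
\exp\int_{[0,\theta]}\frac{z}{1-sz}\,d\sigma(s)
\]
for summable $\alpha_i,\beta_i\ge0$ and a finite positive measure $\sigma$.
\end{cor}
\begin{proof}
Let $\nu$ be admissible. Comparing masses in Definition~\ref{defn:adm} gives
$a_k\le\theta+\nu(\RR)/k$. So on $(\theta+\nu(\RR)/k,\infty)$ the measure $\nu$
has a weakly decreasing integer density. Letting $k\to\infty$, we see that
$\nu=\sum_iL[\theta,\theta+\alpha_i]$ on $(\theta,\infty)$. The converse
follows from Lemma~\ref{lem:factor} below and Lemma~\ref{lem:meas}(3).
\end{proof}

\section{A proof of the classification of positive series}\label{sec:proof1}

We first translate $t$-positivity into a statement about Schur functions. Then
we study the Pad\'e table, and finally we prove Theorems~\ref{thm:class} and
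\ref{thm:sharp}.

\subsection{Technical lemmas}

\begin{lem}\label{lem:factor}
If $\lm$ is connected and occupies rows $1,\dots,k$, then
\begin{equation}\label{eq:factor}
\wg_\lm(B_{a,b};t)=(a-b)\,a^{\lambda_1-\mu_k-1}
\prod_{i=1}^{k-1}(t_i-b)\,t_i^{\lambda_{i+1}-\mu_i-1}.
\end{equation}
Consequently $B_{a,b}$ is skew $t$-positive if $a\ge0$ and
$b\le\min(a,\inf_it_i)$.
\end{lem}
\begin{proof}
Both sides are polynomials, so we may take $a$ generic. Let $M$ be the matrix
in Theorem~\ref{thm:JT}. For $i\le j$ we have $\lambda_i>\mu_j$, and therefore
\[
M_{ij}=(a-b)\,a^{\lambda_i-\mu_j-1}\,
\frac{\prod_{l<j}(a-t_l)}{\prod_{l<i}(a-t_l)}.
\]
The right side, taken for all $i,j$, is a matrix $\xi\eta^T$ of rank at most
one. Thus $M=\xi\eta^T+N$ with $N$ strictly lower triangular. The only possibly
nonzero entry of the adjugate of $N$ is $\prod_i(-N_{i+1,i})$, in position
$(k,1)$. Hence $\det M=M_{1k}\prod_i(-N_{i+1,i})$. With
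$p=\lambda_{i+1}-\mu_i-1\ge0$, partial fractions give
\[
M_{i+1,i}=\frac{a^p(a-b)-t_i^p(t_i-b)}{a-t_i},\qquad\text{so}\qquad
-N_{i+1,i}=\frac{t_i^p(t_i-b)}{a-t_i}.
\]
This proves \eqref{eq:factor}. A general shape is a union of components.
\end{proof}

In the next two lemmas we fix $H$ and a partition $\mu$, and write
$\mu^{[k]}=(\mu_1,\dots,\mu_k)$. Define row vectors
\[
R_m(p)=\big(h_{p-\mu_j+j}(H_m\tau_{j-1})\big)_{j\ge1}.
\]
They satisfy
\begin{equation}\label{eq:R}
R_m(p)=R_{m-1}(p)+t_mR_m(p-1).
\end{equation}
Call $\mathbf m=(m_1,\dots,m_k)$ a \emph{flag} if it is weakly increasing and
$m_i\ge i-1$ for all $i$. For $\lambda\in\Par_k$ let $D(\lambda;\mathbf m)$ be
the determinant formed by the first $k$ entries of the rows
$R_{m_i}(\lambda_i-i)$. The flag $(0,1,\dots,k-1)$ gives
$\wg_{\lambda/\mu^{[k]}}$. If $\mu=\emptyset$, the flag $(m,\dots,m)$ gives
$s_\lambda(H_m)$.

The following lemma is proved by a recursion of the kind used in
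\cite{Kim,Wachs}.

\begin{lem}\label{lem:expand}
The determinant $D(\lambda;\mathbf m)$ equals $\wg_{\lambda/\mu^{[k]}}$ plus a
nonnegative combination of terms $\wg_{\kappa/\mu^{[k]}}$ with
$\kappa\subsetneq\lambda$. If $m_k=k-1$, then only terms with
$\kappa_k=\lambda_k$ occur.
\end{lem}
\begin{proof}
Suppose $\mathbf m\ne(0,1,\dots,k-1)$. Let $j$ be the largest index with
$m_j\ge j$, and let $i$ be the smallest index with $m_i=m_j$. Then
$\mathbf m-\epsilon_i$ is a flag, and either $i=k$ or $m_{i+1}=m_i$. By
\eqref{eq:R},
\[
D(\lambda;\mathbf m)=D(\lambda;\mathbf m-\epsilon_i)
+t_{m_i}D(\lambda-\epsilon_i;\mathbf m).
\]
If $\lambda-\epsilon_i$ is not a partition, the last determinant has two equal
rows or a zero row. If $m_k=k-1$, then $i<k$. Now use induction on
$|\lambda|+\sum_im_i$.
\end{proof}

The next lemma adapts the argument behind Fekete's criterion \cite{Fekete}.

\begin{lem}\label{lem:fekete}
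Let $\lambda,\mu\in\Par_k$ satisfy $\lambda_1>\lambda_k>\mu_k$ and
$\lambda_{i+1}>\mu_i$ for $i<k$. Assume that
\begin{enumerate}
\item $\wg_{\kappa/\mu^{[k-1]}}>0$ for all $\kappa\in\Par_{k-1}$ containing
$\mu^{[k-1]}$, and
\item $\wg_{\kappa/\mu}>0$ for all $\kappa\in\Par_k$ containing $\mu$ with
$\kappa_1-\kappa_k<\lambda_1-\lambda_k$.
\end{enumerate}
Then $\wg_\lm>0$.
\end{lem}
\begin{proof}
Choose $j$ with $\lambda_j>\lambda_{j+1}=\dots=\lambda_k$. Put
$v_i=R_{i-1}(\lambda_i-i)$ for $i\le j$, put $v_i=R_{k-1}(\lambda_k-i)$ for
$j<i\le k$, and let $v=R_{k-1}(\lambda_k-j)$. Consider the list
\[
v_1,\dots,v_j,v,v_{j+1},\dots,v_k.
\]
Let $[x]$ be the determinant of size $k$ obtained by omitting $x$, and let
$[x,y]$ be the determinant of size $k-1$ obtained by omitting $x$ and $y$. In
both cases we use the initial entries of the rows. The three-term Pl\"ucker
relation is
\[
[v]\,[v_1,v_k]=[v_1]\,[v,v_k]+[v_k]\,[v_1,v].
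\]
Row operations based on \eqref{eq:R} show that $[v]=\wg_\lm$.

The other five determinants have the form $D(\cdot\,;\mathbf m)$ for flags
$\mathbf m$. The partitions for $[v_k]$ and $[v_1]$ are
\[
(\lambda_1,\dots,\lambda_j,\lambda_k+1,\dots,\lambda_k+1)\quad\text{and}\quad
(\lambda_2-1,\dots,\lambda_j-1,\lambda_k,\dots,\lambda_k),
\]
and their flags end with $k-1$. By Lemma~\ref{lem:expand} and (2) we get
$[v_k]>0$ and $[v_1]\ge0$. In each of the three smaller determinants the $i$th
part of the partition is at least $\lambda_{i+1}-1\ge\mu_i$. They are positive
by Lemma~\ref{lem:expand} and (1). Hence $[v]>0$.
\end{proof}

\begin{prop}\label{prop:schur}
\leavevmode
\begin{enumerate}
\item A series $H$ is $t$-positive if and only if
\begin{equation}\label{eq:T}
s_\lambda(H_k)\ge0\qquad\text{for all }k\ge0\text{ and }\lambda\in\Par_{k+1}.
\end{equation}
\item It is skew $t$-positive if and only if it is $t^{(j)}$-positive for all
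$j\ge0$.
\end{enumerate}
\end{prop}
\begin{proof}
(1) Lemma~\ref{lem:expand} shows that $t$-positivity implies \eqref{eq:T}. For
the converse, replace $H$ by $He^{\varepsilon z}$ and let $\varepsilon\to0$ at
the end. So we may assume that the inequalities \eqref{eq:T} are strict. We
prove $\wg_\lambda>0$ for $\lambda\in\Par_k$ by induction on $k$ and then on
$\lambda_1-\lambda_k$. If $\lambda_k=0$, we can lower $k$. If $\lambda$ is a
rectangle, we use \eqref{eq:rect}. Otherwise Lemma~\ref{lem:fekete} applies.
Note that for $\lambda\in\Par_k$ this argument needs only
$s_{(n^m)}(H_{m-1})>0$ for $m\le k$.

(2) Necessity follows by moving straight shapes down. Conversely, after the
same perturbation, (1) gives
\[
s_{(n^m)}\Big(H\big/\prod_{i\in I}(1-t_iz)\Big)>0
\]
for every set $I$ of $m-1$ consecutive indices. We prove
$\wg_\lm(H;t^{(j)})>0$ for all $j$ and all $\mu\subseteq\lambda\in\Par_k$, by
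the same double induction. If $\lambda_k=\mu_k$, or $\lambda_{i+1}\le\mu_i$ for
some $i$, then the shape splits into shapes with fewer rows. If $\lambda$ is a
rectangle, we use \eqref{eq:rot} and the last sentence of the proof of (1).
Otherwise Lemma~\ref{lem:fekete} applies.
\end{proof}

The last lemma of this subsection is the pole removal of \cite{ASW}.

\begin{lem}\label{lem:pole}
Let $k\ge1$ and suppose that $s_\lambda(F)\ge0$ on $\Par_{k+1}$. Then
$a=\gr(F)$ is finite, and $s_\lambda((1-az)F)\ge0$ on $\Par_k$.
\end{lem}
\begin{proof}
From $s_{(n,1)}\ge0$ we get $h_{n+1}\le h_1h_n$. So either $F$ is a polynomial
and $a=0$, or all $h_n$ are positive. In the second case $s_{(n,n)}\ge0$ shows
that $h_{n+1}/h_n$ decreases to $a$. Then $s_{(n,\lambda)}/h_n$ tends to a
determinant with first row $(1,a,\dots,a^k)$. Subtracting $a$ times each column
from the next identifies this determinant with $s_\lambda((1-az)F)$.
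\end{proof}

\subsection{The Pad\'e table}

A pair of polynomials $(Q,P)$ has \emph{type $(n,k)$ for $F$} if
\[
\deg P\le n,\qquad\deg Q\le k,\qquad QF-P=O(z^{n+k+1}).
\]
Suppose that $s_{(n^k)}(F)\ne0$. This is the determinant of the linear system
for the nonconstant coefficients of $Q$. So all pairs of type $(n,k)$ are
multiples of a single pair with $Q(0)=P(0)=1$. Expanding the Jacobi--Trudi
determinant of $(n^k,j)$ along its last row, we find for this pair
\begin{equation}\label{eq:pade}
\begin{split}
P&=\sum_{j=0}^n\frac{s_{(n^k,j)}}{s_{(n^k)}}z^j,\qquad
Q=1+\dots+(-1)^k\frac{s_{((n+1)^k)}}{s_{(n^k)}}z^k,\\
QF-P&=(-1)^k\frac{s_{((n+1)^{k+1})}}{s_{(n^k)}}z^{n+k+1}+\cdots,
\end{split}
\end{equation}
where all Schur functions are evaluated at $F$.

For the rest of this subsection, assume that the inequalities \eqref{eq:T} are
strict, and fix $\Gamma\ge h_1(H)+t_1$. For $n,k,d\ge0$ let
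$(Q^d_{n,k},P^d_{n,k})$ be the normalized pair of type $(n,k)$ for $H_{k+d}$.
All Schur functions in \eqref{eq:pade} are then positive. Note that
$P^d_{0,k}=1$ and that $P^d_{n,0}$ is a truncation of $H_d$.

\begin{lem}\label{lem:rel}
There are numbers $u^d_{n,k},w^d_{n,k}>0$ and $c_{n,k},\bar c_{n,k}\ge0$ such
that
\begin{align}
P^d_{n+1,k}&=P^d_{n,k}+u^d_{n,k}\,zP^{d+1}_{n,k-1}&&(k\ge1),\label{eq:a}\\
P^d_{n,k}&=P^d_{n,k+1}+w^d_{n,k}\,zP^{d+1}_{n-1,k}&&(n\ge1),\label{eq:b}\\
P^1_{n,k}&=P^0_{n,k}+c_{n,k}\,zP^1_{n-1,k}&&(n\ge1),\label{eq:c}\\
P^0_{n,k}&=(1-t_{k+1}z)P^1_{n,k}+\bar c_{n,k}\,zP^1_{n,k-1}&&(n,k\ge1).
\label{eq:d}
\end{align}
\end{lem}
\begin{proof}
Each of the following four pairs is divisible by $z$:
\begin{gather*}
\big(Q^d_{n+1,k}-Q^d_{n,k},\ P^d_{n+1,k}-P^d_{n,k}\big),\\
\big((1-t_{k+d+1}z)Q^d_{n,k}-Q^d_{n,k+1},\ P^d_{n,k}-P^d_{n,k+1}\big),\\
\big(Q^1_{n,k}-(1-t_{k+1}z)Q^0_{n,k},\ P^1_{n,k}-P^0_{n,k}\big),\\
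\big(Q^0_{n,k}-Q^1_{n,k},\ P^0_{n,k}-(1-t_{k+1}z)P^1_{n,k}\big).
\end{gather*}
After division by $z$ they have, in this order, type $(n,k-1)$ for $H_{k+d}$,
type $(n-1,k)$ for $H_{k+d+1}$, type $(n-1,k)$ for $H_{k+1}$, and type
$(n,k-1)$ for $H_k$. Each is thus a multiple of the corresponding normalized
pair, which gives the four identities.

The signs of the multipliers follow from \eqref{eq:pade}. For the first and
fourth pairs compare the coefficients of $z^{n+1}$ in $P$. For the second
compare the coefficients of $z^{n+k+1}$ in $QF-P$. For the third compare the
coefficients of $z^{k+1}$ in $Q$.
\end{proof}

Put $r^d_{n,k}=h_1(P^d_{n,k})$. By Lemma~\ref{lem:rel}, the polynomials
$P^d_{n,k}$ increase with $n$ and decrease with $k$. Moreover,
\begin{gather*}
0\preceq P^d_{n,k}\preceq H_d,\qquad 0\le r^0_{n,k}\le r^1_{n,k}\le\Gamma,\\
u^d_{n,k}=r^d_{n+1,k}-r^d_{n,k},\qquad w^d_{n,k}=r^d_{n,k}-r^d_{n,k+1},\qquad
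c_{n,k}=r^1_{n,k}-r^0_{n,k}.
\end{gather*}
When $n,k\ge1$ are understood, we abbreviate
\[
u=u^0_{n,k},\quad w=w^0_{n,k},\quad u'=u^1_{n-1,k},\quad w'=w^1_{n,k-1},\quad
c=c_{n,k},\quad\bar c=\bar c_{n,k}.
\]
Adding \eqref{eq:c} and \eqref{eq:d} gives
$t_{k+1}P^1_{n,k}=cP^1_{n-1,k}+\bar cP^1_{n,k-1}$. Its first two coefficients
say that
\begin{equation}\label{eq:cc}
c+\bar c=t_{k+1},\qquad cu'=\bar cw'.
\end{equation}
Computing $P^0_{n+1,k}-P^0_{n,k+1}$ in two ways from \eqref{eq:a} and
\eqref{eq:b} gives
\[
uP^1_{n,k-1}+wP^1_{n-1,k}=(w^0_{n+1,k}+u^0_{n,k+1})P^1_{n,k}.
\]
The first two coefficients of this identity yield
\begin{equation}\label{eq:uw}
uw'=wu'.
\end{equation}

The next lemma is the key estimate.

\begin{lem}\label{lem:area}
Let $A_{n,k}=uw(u'+w')$. Then $\sum_{n,k\ge1}A_{n,k}\le8h_1(H)h_2(H)$.
\end{lem}
\begin{proof}
Consider the points $p_{n,k}=(h_1(P^0_{n,k}),h_2(P^0_{n,k}))$. They lie in the
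rectangle $[0,h_1(H)]\times[0,h_2(H)]$ of the $(x,y)$-plane. Follow the closed
polygon
\[
p_{n,k+1}\to p_{n,k}\to p_{n+1,k}\to p_{n+1,k+1}\to p_{n,k+1}.
\]
By \eqref{eq:a} and \eqref{eq:b}, its first two edges are $w\,(1,r^1_{n-1,k})$
and $u\,(1,r^1_{n,k-1})$, and its last two edges are both parallel to
$(1,r^1_{n,k})$. So it is a triangle, with signed area
\[
-\oint y\,dx=\tfrac12uw\,(r^1_{n,k-1}-r^1_{n-1,k})=\tfrac12A_{n,k}.
\]
Sum this over $1\le n\le N$ and $1\le k\le K$. The interior edges cancel,
leaving the integral of $-y\,dx$ over four polygonal paths. On each of them $x$
is monotone, so each contributes at most $h_1(H)h_2(H)$.
\end{proof}

\begin{lem}\label{lem:delta}
Let $\delta_k=(1+t_{k+1})\sum_{n\ge1}uw'$. If \eqref{eq:div} holds, then
$\liminf_k\delta_k=0$.
\end{lem}
\begin{proof}
By \eqref{eq:uw} we have $(uw')^2=uw\,u'w'\le A_{n,k}\min(u',w')$. By
\eqref{eq:cc},
\[
t_{k+1}\min(u',w')\le cu'+\bar cw'=2cu'\le2\Gamma u'.
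\]
Hence $(1+t_{k+1})(uw')^2\le(1+2\Gamma)A_{n,k}\,u'$. Since
$\sum_nu'\le\Gamma$, the Cauchy--Schwarz inequality gives
\[
\frac{\delta_k^2}{1+t_{k+1}}\le\Gamma(1+2\Gamma)\sum_{n\ge1}A_{n,k}.
\]
The right side is summable in $k$ by Lemma~\ref{lem:area}. Together with
\eqref{eq:div} this proves the claim.
\end{proof}

\subsection{Proof of Theorems~\ref{thm:class} and \ref{thm:sharp}}

\begin{prop}\label{prop:key}
If \eqref{eq:div} holds and $H$ is $t$-positive, then $H=E_\nu$ for some
$\nu\in\MM$.
\end{prop}
\begin{proof}
Let $\Gamma=h_1(H)+t_1+1$. Since $\CC_\Gamma$ is compact, it suffices to show
that $He^{\varepsilon z}\in\CC_\Gamma$ for $0<\varepsilon\le1$. Replacing $H$
by $He^{\varepsilon z}$, we are in the setting of the previous subsection.

By monotonicity the limits $F^d_k=\lim_nP^d_{n,k}$ exist, and $F^0_0=H$. The
limits $w_k=\lim_nw^0_{n,k}$ and $c_k=\lim_nc_{n,k}$ also exist and lie in
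$[0,\Gamma]$. Equations \eqref{eq:b} and \eqref{eq:c} become
\[
F^0_k=F^0_{k+1}+w_kzF^1_k,\qquad F^1_k=F^0_k+c_kzF^1_k.
\]
Eliminating $F^1_k$ and iterating, we obtain
\begin{equation}\label{eq:outer}
H=F^0_k\prod_{j=0}^{k-1}B_{c_j+w_j,\,c_j}.
\end{equation}

Now fix $k\ge1$. By \eqref{eq:b} we have
$P^1_{n,k}=P^1_{n,k-1}-w'zP^2_{n-1,k-1}$. Substituting this in \eqref{eq:d}
gives
\[
P^0_{n,k}=(1-cz)P^1_{n,k-1}-w'z(1-t_{k+1}z)P^2_{n-1,k-1}.
\]
Solve for $P^1_{n,k-1}$ and use \eqref{eq:a}. For $n\ge1$ the result is
\begin{equation}\label{eq:step}
P^0_{n+1,k}=B_{c,\,c-u}\,P^0_{n,k}
+uw'\,\frac{z^2(1-t_{k+1}z)}{1-cz}\,P^2_{n-1,k-1}.
\end{equation}
Also $P^0_{1,k}=B_{0,\,-u^0_{0,k}}$. Put $c_{0,k}=0$ and
\[
G_{N,k}=\prod_{n=0}^{N-1}B_{c_{n,k},\;c_{n,k}-u^0_{n,k}}.
\]
Since $c_{n,k}\le\Gamma$ and $\sum_nu^0_{n,k}\le\Gamma$, every subproduct of
$G_{N,k}$ is $\preceq\exp(\Gamma z/(1-\Gamma z))$. Iterating \eqref{eq:step}
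therefore gives
\[
\pm(P^0_{N,k}-G_{N,k})\preceq\delta_k\,\frac{z^2(1+z)}{1-\Gamma z}\,H_2(z)\,
\exp\frac{\Gamma z}{1-\Gamma z},
\]
uniformly in $N$.

The series $G_{N,k}\prod_{j<k}B_{c_j+w_j,\,c_j}$ lies in $\CC_\Gamma$. Indeed,
its measure is a sum of measures $L[b,a]$ with $a\ge0$ and
$[b,a]\subseteq[-\Gamma,2\Gamma]$. Its mass is
$r^0_{N,k}+h_1(H)-h_1(F^0_k)\le\Gamma$. The product over $j<k$ is bounded
coefficientwise, uniformly in $k$. Let $N\to\infty$, and then let $k\to\infty$
along a sequence with $\delta_k\to0$, which exists by Lemma~\ref{lem:delta}. By
\eqref{eq:outer}, $H$ lies in the closure of $\CC_\Gamma$, hence in
$\CC_\Gamma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:class}]
The last assertion is Proposition~\ref{prop:schur}(2). Write
$\nu_k=\nu+\sum_{i\le k}L[0,t_i]$, so that $H=E_\nu$ gives $H_k=E_{\nu_k}$.

Let $\nu$ be $t$-admissible and $H=E_\nu$. We check \eqref{eq:T}. The case
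$k=0$ is Lemma~\ref{lem:meas}(2). For $k\ge1$ we have
$H_k=E_\sigma/\prod_{i\le k}(1-a_iz)$, where $\sigma\in\MM$ is supported in
$(-\infty,a_k]$. By Lemmas~\ref{lem:meas}(3) and \ref{lem:factor}, $E_\sigma$
is positive for the parameter sequence $(a_1,\dots,a_k,a_k,\dots)$.
Proposition~\ref{prop:schur}(1), applied to that sequence, gives
$s_\lambda(H_k)\ge0$ on $\Par_{k+1}$. So \eqref{eq:T} holds and $H$ is
$t$-positive.

Conversely, assume \eqref{eq:div} and let $H$ be $t$-positive. By
Proposition~\ref{prop:key}, $H=E_\nu$ with $\nu\in\MM$. Put $M_k=\gr(H_k)$ for
$k\ge1$. These numbers are finite by Lemma~\ref{lem:pole}. Since the $H_k$ have
nonnegative coefficients, $M_k=\max(M_{k-1},t_k)$ for $k\ge2$. Define
\[
H^*=(1-M_1z)H_1,\qquad t^*_{k-1}=\min(M_{k-1},t_k)\quad(k\ge2).
\]
The multisets $\{M_{k-1},t_k\}$ and $\{M_k,t^*_{k-1}\}$ coincide. By induction,
\[
H^*\big/\prod_{i=1}^{k-1}(1-t^*_iz)=(1-M_kz)H_k\qquad(k\ge1).
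\]
Lemma~\ref{lem:pole} and Proposition~\ref{prop:schur}(1) now show that $H^*$ is
$t^*$-positive. The sequence $t^*$ satisfies \eqref{eq:div} because
$t^*_{k-1}\le t_k$. Hence $H^*=E_{\nu^*}$ with $\nu^*\in\MM$, and
\begin{equation}\label{eq:star}
\nu_k=L[0,M_k]+\nu^*+\sum_{i=1}^{k-1}L[0,t^*_i].
\end{equation}
By Lemma~\ref{lem:meas}(2), $\nu_k$ is supported in $(-\infty,M_k]$.

We prove the $k$th condition of Definition~\ref{defn:adm} for all such pairs
$(H,t)$ at once, by induction on $k$. For $k=1$ it follows from \eqref{eq:star}
with $a_1=M_1$. For $k\ge2$, the $(k-1)$st condition for $(H^*,t^*)$ supplies
numbers $a_2\ge\dots\ge a_k$. By \eqref{eq:star} we have $L[0,a_2]\le\nu_k$, so
$a_2\le M_k$. Taking $a_1=M_k$ completes the induction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
Since $t_k\to\infty$, the number $m$ is finite. Let $t'$ be obtained from $t$
by replacing each zero with $1$. Choose $\varepsilon>0$ with
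$\varepsilon\sum_k1/t'_k\le1$.

Let $G$ be a series without constant term, and consider the partitions inside a
fixed rectangle. By \eqref{eq:branch}, the matrices
$(\wg_\lm(e^{\theta G};t'))_{\mu,\lambda}$ form a one-parameter group. Its
generator $Z(G)$ is linear in $G$. Differentiating \eqref{eq:factor} with
respect to $b$ at $b=a$, we find that the $(\mu,\lambda)$ entry of
$Z(z/(1-az))$ is zero unless $\lm$ is nonempty and connected. In that case it
is a polynomial of the form
\[
f(a)=C\,a^{l}\prod_{i\in I}(t'_i-a),\qquad C>0,\quad l\ge0,
\]
for a finite set $I$. The corresponding entry of $Z(z+\varepsilon z^2)$ is
$f(0)+\varepsilon f'(0)$. For $l\ge1$ this is clearly nonnegative. For $l=0$ it
equals $f(0)(1-\varepsilon\sum_{i\in I}1/t'_i)\ge0$. So the generator has
nonnegative entries, and $e^{z+\varepsilon z^2}$ is skew $t'$-positive.

Let $H=e^{z+\varepsilon z^2}/(1-z)^m$. For any finite set $I$, the series
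$H/\prod_{i\in I}(1-t_iz)$ equals
$e^{z+\varepsilon z^2}/\prod_{i\in I}(1-t'_iz)$ times a nonnegative power of
$1/(1-z)$. By Proposition~\ref{prop:schur}, $H$ is skew $t$-positive.

If $H=E_\nu$, then the signed measure $\nu-mL[0,1]$ has moments
$1,\varepsilon,0,0,\dots$. Multiplying it by $s^2$ gives the zero measure, so
it is supported at $0$. This contradicts $\varepsilon\ne0$.
\end{proof}

\section{A proof of the classification of eigenfunctions}\label{sec:proof2}

We now prove Theorem~\ref{thm:tasep}. Products of the $\wg_\lambda$ have
structure constants of both signs, so the usual ring theorem of Vershik and
Kerov does not apply. Instead we show that an extreme point is a limit of
determinantal functionals, and that a determinantal solution of
\eqref{eq:harm} must be multiplicative.

\subsection{Technical lemmas}

Let $\psi_\kappa(f)$ be the coefficient of $\wg_\kappa$ in $f\in\Lambda$. Fix
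$N\ge1$ and variables $y_1,\dots,y_N$, and put
\[
W(z)=\frac{\tau_N(z)}{\prod_i(1-y_iz)},\qquad
\Delta=\prod_{i<j}(y_i-y_j),\qquad\omega_i(y)=\prod_{l=i}^N(y-t_l).
\]
Let $[b]_+$ be the polynomial part of a Laurent polynomial $b(y)$. The next
lemma is an integral form of the known duality between refined Grothendieck
polynomials and their duals \cite{HJKSS}.

\begin{lem}\label{lem:dual}
For $\kappa\in\Par_N$ and $f\in\Lambda$,
\begin{equation}\label{eq:dual}
\psi_\kappa(f)=\oint\cdots\oint f(W)\,\Delta\,\prod_{i=1}^N
\frac{dy_i}{2\pi\sqrt{-1}\;y_i^{\kappa_i}\,\omega_i(y_i)},
\end{equation}
where the contours are large circles.
\end{lem}
\begin{proof}
It suffices to take $f=\wg_\lambda$. Suppose first that $\lambda\in\Par_N$. By
\eqref{eq:straight} and the bialternant formula for Schur polynomials,
\[
\wg_\lambda(W;t)\,\Delta=\det\big([y^{\lambda_i-1}\omega_i]_+(y_j)\big)_{1\le i,j\le N}.
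\]
The terms removed by $[\ ]_+$ contribute nothing to the integrals. So the right
side of \eqref{eq:dual} is the determinant whose $(i,j)$ entry is the
coefficient of $y^{-1}$, at infinity, in
$y^{\lambda_i-\kappa_j-1}\omega_i/\omega_j$. This entry equals
$h_{\lambda_i-\kappa_j-i+j}(\tau_{j-1}/\tau_{i-1})$. By Theorem~\ref{thm:JT}
the determinant is $\wg_{\lambda/\kappa}$ evaluated at the series $1$, that is,
at $x=0$. It is therefore $1$ if $\lambda=\kappa$ and $0$ otherwise.

Now suppose that $\lambda$ has more than $N$ parts, and take the $y_l$ generic.
For $i\le N+1$ and $n\ge2-i$, partial fractions write $h_n(W/\tau_{i-1})$ as a
combination of $y_1^n,\dots,y_N^n$ with coefficients independent of $n$. Hence
the first $N+1$ rows in \eqref{eq:straight} are linearly dependent, and
$\wg_\lambda(W;t)=0$.
\end{proof}

\begin{lem}\label{lem:pieri}
We have $h_1\wg_\lambda=\sum_{\kappa=\lambda+\square}\wg_\kappa-q(\lambda)\wg_\lambda$.
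\end{lem}
\begin{proof}
Insert the factor $h_1(W)=\sum_{i\le N}(y_i-t_i)$ in \eqref{eq:dual}. If
$\kappa_i>\kappa_{i+1}$, the $i$th term contributes
$\psi_{\kappa-\epsilon_i}(f)-t_i\psi_\kappa(f)$. If $\kappa_i=\kappa_{i+1}$, it
contributes zero. Indeed, the integrand is then antisymmetric in $y_i,y_{i+1}$
when $i<N$, and polynomial in $y_N$ when $i=N$. Now take $f=\wg_\lambda$.
\end{proof}

Following \cite{BOS}, call a linear functional $\psi$ on $\Lambda$
\emph{Giambelli compatible} if $\psi(1)=1$ and, in Frobenius notation,
\[
\psi(s_{(a_1,\dots,a_r|b_1,\dots,b_r)})=\det\big(\psi(s_{(a_i|b_j)})\big)_{1\le i,j\le r}.
\]
For $\theta>0$ put
\[
\psi_{\kappa,\theta}(f)=\sum_{n\ge0}\frac{\theta^n}{n!}\psi_\kappa(h_1^nf),\qquad
K_\theta(\mu,\kappa)=\psi_{\kappa,\theta}(\wg_\mu).
\]
By Lemma~\ref{lem:pieri}, $K_\theta$ is the exponential of $\theta$ times the
triangular matrix with entries $1$ at $(\lambda,\lambda+\square)$ and
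$-q(\lambda)$ at $(\lambda,\lambda)$. So $K_\theta(\mu,\kappa)$ is positive if
$\mu\subseteq\kappa$ and zero otherwise. Up to rescaling, $K_\theta$ is the
transition function of TASEP, whose determinantal structure is well known
\cite{RS}. We need it in the following form.

\begin{lem}\label{lem:giambelli}
The functional $\psi_{\kappa,\theta}/\psi_{\kappa,\theta}(1)$ is Giambelli
compatible.
\end{lem}
\begin{proof}
Take any $N$ with $\kappa\in\Par_N$, and let
$b_p(y)=[y^{p+N}\tau_N(1/y)]_+$ for $p\ge-N$. For $\mu\in\Par_N$ we have
$s_\mu(W)\Delta=\det(b_{\mu_i-i}(y_j))$. By \eqref{eq:dual},
\[
\psi_{\kappa,\theta}(s_\mu)=\det\left(\oint
\frac{e^{\theta(y-t_j)}\,b_{\mu_i-i}(y)}{2\pi\sqrt{-1}\;y^{\kappa_j}\,\omega_j(y)}\,dy
\right)_{1\le i,j\le N}.
\]
Thus these numbers are the maximal minors of one matrix with rows indexed by
$p\ge-N$. Normalize it by column operations so that the rows $-1,\dots,-N$ form
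the identity matrix. Its other entries are then, up to sign, the minors for
hooks, and deleting the unit rows from a maximal minor gives Giambelli's
determinant. Since $N$ is arbitrarily large, the lemma follows.
\end{proof}

\begin{lem}\label{lem:mult}
If $\psi$ is Giambelli compatible and $\psi(h_1f)=\psi(h_1)\psi(f)$ for all
$f$, then $\psi$ is a homomorphism.
\end{lem}
\begin{proof}
Put $x_{a,b}=\psi(s_{(a|b)})$. Apply $\psi$ to the Pieri rule for
$h_1s_{(a|b)}$. This gives
\[
x_{0,0}x_{a,b}=x_{a+1,b}+x_{a,b+1}+(x_{a,b}x_{0,0}-x_{a,0}x_{0,b}).
\]
The bracket comes from the shape $(a,0|b,0)$. It vanishes when $ab=0$, which is
when that shape is absent. Hence $x_{a,b+1}=x_{a,0}x_{0,b}-x_{a+1,b}$, so the
numbers $x_{a,0}$ determine all $x_{a,b}$, and therefore $\psi$. The
homomorphism with $h_{a+1}\mapsto x_{a,0}$ satisfies the same hypotheses, so it
equals $\psi$.
\end{proof}

Let $t$ be bounded by $T$, let $\gamma>0$, and let $\phi\in\Phi_\gamma$. By
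\eqref{eq:harm}, if $\phi(\lambda)=0$ then $\phi$ vanishes on all partitions
containing $\lambda$. Let $(X_\theta)_{\theta\ge0}$ be the Markov chain on
$\{\phi>0\}$ that starts at $\emptyset$ and jumps from $\lambda$ to
$\kappa=\lambda+\square$ at rate $\phi(\kappa)/\phi(\lambda)$. A partition of
$j$ has at most $\sqrt{2j}$ corners, so the total jump rate satisfies
\begin{equation}\label{eq:rate}
\gamma\le\gamma+q(\lambda)\le\gamma+T\sqrt{2|\lambda|}.
\end{equation}
In particular the chain does not explode. Its transition probabilities are
\[
e^{-\gamma\theta}K_\theta(\mu,\kappa)\,\phi(\kappa)/\phi(\mu).
\]

\begin{lem}\label{lem:tail}
If $\phi$ is an extreme point of $\Phi_\gamma$, then the tail $\sigma$-field of
$(X_\theta)$ is trivial.
\end{lem}
\begin{proof}
Let $U$ be a tail event and put $f(\theta,\lambda)=\PP(U\mid X_\theta=\lambda)$
for $\theta>0$. For the chain started at $\lambda$, let $S_n$ be the time of
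the $n$th jump and $Y_n$ the state after it. The strong Markov property gives
\begin{equation}\label{eq:sm}
f(\theta,\lambda)=\mathbb E\,f(\theta+S_n,Y_n).
\end{equation}

Given $Y_0,\dots,Y_n$, the time $S_n$ is a sum of independent exponential
variables. So its density $p_n$ is log-concave, and hence unimodal. By Fourier
inversion and \eqref{eq:rate}, for $n\ge2$,
\[
\sup p_n\le\frac1{2\pi}\int_\RR\prod_{j=|\lambda|}^{|\lambda|+n-1}
\left(1+\frac{\xi^2}{(\gamma+T\sqrt{2j})^2}\right)^{-1/2}d\xi.
\]
Since $\sum_j(\gamma+T\sqrt{2j})^{-2}=\infty$, this bound tends to $0$ by
dominated convergence. Unimodality gives
$\int|p_n(s)-p_n(s-\delta)|\,ds\le2\delta\sup p_n$ for $\delta>0$. By
\eqref{eq:sm}, $f$ does not depend on $\theta$.

The case $n=1$ of \eqref{eq:sm} now says that $f\phi$ satisfies
\eqref{eq:harm}. So does $(1-f)\phi$, and both are nonnegative. Since $\phi$ is
extreme, $f$ is constant. The martingale $f(X_\theta)$ converges to the
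indicator of $U$, so $\PP(U)\in\{0,1\}$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:tasep}}

If $\gamma=0$, then $\Phi_\gamma$ has one element, corresponding to $\nu=0$.
Assume $\gamma>0$. Identify a function $\phi$ with the linear functional on
$\Lambda$ that sends $\wg_\lambda$ to $\phi(\lambda)$. By
Lemma~\ref{lem:pieri}, equation \eqref{eq:harm} says that
$\phi(h_1f)=\gamma\phi(f)$ for all $f$. Let $\Omega\subseteq\Phi_\gamma$ be the
set of homomorphisms in $\Phi_\gamma$. By Theorem~\ref{thm:class}, $\Omega$
consists of the functions $\wg_\lambda(E_\nu;t)$ with $\nu$ admissible and
$\nu(\RR)=\gamma$.

Let $\phi$ be extreme. We use the ergodic method of Vershik and Kerov
\cite{VK}. By Lemma~\ref{lem:tail} and reverse martingale convergence, almost
surely, for all $\mu$,
\[
\frac{K_1(\emptyset,\mu)K_n(\mu,X_{n+1})}{K_{n+1}(\emptyset,X_{n+1})}
=\PP(X_1=\mu\mid X_{n+1})\longrightarrow
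\PP(X_1=\mu)=e^{-\gamma}K_1(\emptyset,\mu)\phi(\mu)
\]
as $n\to\infty$. Dividing by the same relation for $\mu=\emptyset$, we obtain
\[
\phi(\mu)=\lim_{n\to\infty}\frac{K_n(\mu,X_{n+1})}{K_n(\emptyset,X_{n+1})}.
\]
So $\phi$ is a pointwise limit of the functionals in Lemma~\ref{lem:giambelli},
and it is Giambelli compatible. Lemma~\ref{lem:mult} shows that
$\phi\in\Omega$.

By \eqref{eq:harm}, each coordinate $\phi(\lambda)$ is bounded on
$\Phi_\gamma$. Hence $\Phi_\gamma$ is compact and metrizable for pointwise
convergence, and $\Omega$ is a closed subset. By Choquet's theorem
\cite{Phelps}, every element of $\Phi_\gamma$ is the barycenter of a
probability measure on $\Omega$. The elements of $\Lambda$ give an algebra of
continuous functions on $\Omega$ that contains the constants and separates
points. By the Stone--Weierstrass theorem the representing measure is unique.
Uniqueness implies that every point of $\Omega$ is extreme. \qed

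\end{document}
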